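\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Rad}{\mathcal R}
\newcommand{\one}{\mathbf 1}
\newcommand{\rd}{\operatorname{rd}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\title{Spectral Hypergraph Sparsifiers of Linear Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By a theorem of Batson, Spielman and Srivastava, every graph on $n$ vertices has an $\epsilon$-spectral sparsifier with $O(n/\epsilon^2)$ edges. For hypergraphs, whose energy is not a quadratic form, a sequence of works has brought the size down to $O(n\log n/\epsilon^2)$. Whether the last logarithm is needed has remained open.

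We prove that every weighted hypergraph on $n$ vertices has an $\epsilon$-spectral sparsifier with $O(n/\epsilon^2)$ hyperedges. The implied constant is absolute, so the bound depends neither on the rank nor on the weights. It is optimal whenever $1/\epsilon$ is at most a fixed power of $n$. The proof is existential and does not give a polynomial-time algorithm.

We reduce sparsification to describing a mixture of potential vectors by $O(n)$ bits, in such a way that the energy of each hyperedge can be estimated. Two tools make this possible. One is a chaining argument in which sampled potentials are identified by hash values of constant average length. The other is a system of coordinates for potentials, built from the shortest-path metric of the hypergraph, in which the range over any hyperedge can be read off with errors that are square-summable across scales.
\end{abstract}

\tableofcontents

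\section{Introduction}

Let $H=(V,E,w)$ be a hypergraph with $n$ vertices, $m$ hyperedges and positive weights. The \emph{energy} of a potential $x\in\R^V$ is
\[
Q_H(x)=\sum_{e\in E}w(e)\,Q_e(x),\qquad\text{where}\qquad Q_e(x)=\max_{u,v\in e}(x_u-x_v)^2 .
\]
For a graph this is the quadratic form of the Laplacian. For the indicator vector of a vertex set it is the weight of the corresponding cut. An \emph{$\epsilon$-spectral sparsifier} of $H$ is a reweighted subhypergraph $\wt H$ with
\begin{equation}\label{eq:sparsifier}
|Q_{\wt H}(x)-Q_H(x)|\le\epsilon\, Q_H(x)\qquad\text{for all }x\in\R^V .
\end{equation}

Soma and Yoshida~\cite{SY19} introduced this notion and obtained sparsifiers with $\wt O(n^3/\epsilon^2)$ hyperedges. In terms of the rank $r=\max_e|e|$, bounds of $\wt O(nr^3/\epsilon^2)$~\cite{BST19} and $\wt O(nr/\epsilon^{O(1)})$~\cite{KKTY21a} followed. Kapralov, Krauthgamer, Tardos and Yoshida~\cite{KKTY21b} gave the first nearly linear bound valid for all ranks, namely $O(n\epsilon^{-4}\log^3n)$. Lee~\cite{Lee23} and Jambulapati, Liu and Sidford~\cite{JLS23} improved it to $O(n\epsilon^{-2}\log n\log r)$, and Liu and Zhang~\cite{LZ26} recently reached $O(n\epsilon^{-2}\log n)$.

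The nearly linear bounds all come from independent sampling, which needs a factor of $\log n$ already on the complete graph. For graphs this factor was removed by Batson, Spielman and Srivastava~\cite{BSS12}, using linear algebra. Liu and Zhang leave open whether it can be removed for hypergraphs. We show that it can.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that for every $0<\epsilon<1$, every weighted hypergraph on $n$ vertices has an $\epsilon$-spectral sparsifier with at most $Cn/\epsilon^2$ hyperedges.
\end{theorem}

The theorem applies in particular to \emph{cut sparsifiers}, for which \eqref{eq:sparsifier} is required only for $x\in\{0,1\}^V$. The best earlier bound that we know of for hypergraph cut sparsifiers is $O(n\log n/\epsilon^2)$, due to Chen, Khanna and Nagda~\cite{CKN20}.

Graphs already require $\Omega(n/\epsilon^2)$ edges when $\epsilon\ge1/\sqrt n$~\cite{ACK16,CKST19}. A short argument shows that for hypergraphs the bound remains tight for every inverse-polynomial $\epsilon$.

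\begin{proposition}\label{prop:lower}
For every $k\ge2$ and $n>k$ there is a hypergraph of rank $k+1$ on $n$ vertices such that, for all $0<\epsilon\le1/2$, each of its $\epsilon$-cut sparsifiers has $\Omega_k(\min\{n/\epsilon^2,n^k\})$ hyperedges.
\end{proposition}

Theorem~\ref{thm:main} concerns size only. The larger sparsifiers of~\cite{KKTY21b,JLS23} can be computed efficiently, whereas we do not know how to attain $O(n/\epsilon^2)$ hyperedges in polynomial time.

\subsection{Additional Related Work}

Cut sparsifiers of graphs are due to Bencz\'ur and Karger~\cite{BK15}, and spectral sparsifiers to Spielman and Teng~\cite{ST11}; see also~\cite{SS11}. Kogan and Krauthgamer~\cite{KK15} studied cut sparsifiers of hypergraphs. Sparsifiers of nearly linear size for general sums of norms appear in~\cite{JLLS23}.

Reis and Rothvoss~\cite{RR20} showed how to obtain linear-size graph sparsifiers by repeated partial coloring, and we use the same outer iteration. They recently proved the bound $O(n/\epsilon^2)$ for $\ell_1$ sparsifiers~\cite{RR26}, and Basu, Kothari, Meka and Tudose~\cite{BKMT26} then obtained optimal sparsifiers for abelian Cayley graphs and binary linear codes. These two proofs find a partial coloring through a lower bound on a volume. We find it through an upper bound on a Rademacher average.

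Several of our ingredients are adapted from other areas. Sampling coordinates above a common random threshold is the idea behind priority sampling~\cite{DLT07}, precision sampling~\cite{AKO11} and the inner-product sketches of~\cite{DFMSZ23}. The links of Section~\ref{sec:links} are a variant of the near-additive spanners and emulators of Elkin and Peleg~\cite{EP04} and Thorup and Zwick~\cite{TZ06}. Chaining with entropies in place of covering numbers is used, for example, in~\cite{AAV18}. Rounding a potential at a sequence of resolutions is central to~\cite{KKTY21b}.

\section{Preliminaries}

Logarithms are to base $2$, and $t_+=\max\{t,0\}$. Hyperedges have at least two vertices, and parallel hyperedges are allowed. A \emph{mixture} is a finitely supported nonnegative measure $\mu$ on $\R^V$, of any total mass. We write $\mu(f)=\int f\,d\mu$.

\begin{definition}
The \emph{energy vector} of a mixture $\mu$ is $(w(e)\mu(Q_e))_{e\in E}$. We denote by $T(H)$ the set of energy vectors that lie in $[0,1]^E$.
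\end{definition}

\subsection{Sampling at All Scales}

The following notation is used in Sections~\ref{sec:tags}--\ref{sec:main}, where $H$ is fixed and connected. The \emph{length} $\ell_e$ of $e$ is the power of two in $[w(e)^{-1/2},2w(e)^{-1/2})$. Put
\[
N_e(x)=\sqrt{Q_e(x)}\,/\,\ell_e .
\]
Let $d(u,v)$ be the least total length of a chain of hyperedges joining $u$ to $v$. A mixture is \emph{admissible} if $\mu(N_e^2)\le1$ for every $e$. Each point of $T(H)$ is the energy vector of an admissible mixture.

A \emph{gauge} is a function $\tau:\R^V\to[0,\infty)$ with $\tau(sx)=s^2\tau(x)$ for $s>0$. It has \emph{mass at most $M$} if $\mu(\tau)\le M$ for every admissible $\mu$. Thus $N_e^2$ has mass at most $1$. By the triangle inequality in $L_2(\mu)$, the gauge $(x_u-x_v)^2$ has mass at most $d(u,v)^2$.

For an admissible $\mu$, define a measure $\Lambda=\Lambda_\mu$ by
\[
\int f\,d\Lambda=\int\sum_{i\in\Z}4^{-i}f(2^ix)\,d\mu(x).
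\]

\begin{fact}\label{fact:tail}
If $\tau$ is a gauge of mass at most $M$, then $\Lambda(\tau\ge u)\le2M/u$ for all $u>0$, and $\int_{\tau\ge1}(1+\log\tau)\,d\Lambda=O(M)$.
\end{fact}

Indeed, the sum of $4^{-i}$ over all $i$ with $4^i\tau(x)\ge u$ is at most $2\tau(x)/u$. The second bound follows from the first.

A \emph{sample} from $\mu$ is a Poisson process $Z$ of intensity $\Lambda$. That is, independently for each $x$ in the support of $\mu$ and each $i\in\Z$, we place a Poisson number of points at $2^ix$, with mean $4^{-i}\mu(\{x\})$. Points at the same location are regarded as distinct. Each point also receives a \emph{tag}, an independent uniformly random infinite binary string. We use the standard identities
\[
\E\sum_{z\in Z}f(z)=\int f\,d\Lambda,\qquad
\E\sum_{z\ne z'\in Z}f(z)f(z')=\Big(\int f\,d\Lambda\Big)^2 .
\]

\subsection{Rademacher Averages}

For a bounded set $T\subseteq\R^m$, let $\Rad(T)=\E\sup_{y\in T}\langle\xi,y\rangle$, where $\xi$ is uniform in $\{\pm1\}^m$.

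\begin{fact}[Sauer--Shelah~\cite{Sau72,She72}]\label{fact:sauer}
If $T\subseteq\{\pm1\}^m$ and $|T|>\sum_{i\le p}\binom mi$, then $T$ realizes all sign patterns on some set of more than $p$ coordinates. Consequently $\Rad(T)>p$.
\end{fact}

For the consequence, choose an element of $T$ that agrees with $\xi$ on these coordinates, without looking at the other signs.

\begin{lemma}\label{lem:entropy}
Let $D$ be a discrete random variable of entropy at most $b$, jointly distributed with $\xi$, and let $F$ take values in $\R^m$. Then $\E\langle\xi,F(D)\rangle\le\sqrt{2b\,\E\|F(D)\|_2^2}$.
\end{lemma}

\begin{proof}
Let $p$ be the law of $D$ and let $\lambda>0$. For each fixed value $\delta$ of $D$, the expectation over $\xi$ of $\exp(\lambda\langle\xi,F(\delta)\rangle-\lambda^2\|F(\delta)\|_2^2/2)$ is at most $1$. Averaging over $\delta$ with weights $p(\delta)$ and keeping only the term $\delta=D$ gives
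\[
\E\Big[p(D)\exp\big(\lambda\langle\xi,F(D)\rangle-\lambda^2\|F(D)\|_2^2/2\big)\Big]\le1 .
\]
Apply Jensen's inequality and optimize over $\lambda$.
\end{proof}

\section{Technical Overview}

This section is informal and is not used in the proofs.

\subsection{Sparsification and Compression}

It suffices to delete a constant fraction of the hyperedges at the price of relative error $O(\sqrt{n/m})$, since these errors form a geometric series. By duality, such a step can fail only if mixtures of potentials produce exponentially many sign patterns on the hyperedges. We rule this out by proving that $\Rad(T(H))=O(\sqrt{nm})$.

To do so we compress an admissible mixture $\mu$. We construct functions $\theta_e$ for which $X_e=\sum_{z\in Z}\theta_e(z)$ is an unbiased estimate of $w(e)\mu(Q_e)$ with bounded variance. We then show that $O(hn)$ bits about $Z$ determine the vector $X$ up to squared error $O(2^{-h}m)$. Chaining over $h$ gives the bound.

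\subsection{Identifying the Sampled Potentials}

Suppose that we store only a few normalized differences $(z_u-z_v)/d(u,v)$, and only when they exceed $1$ in absolute value. By Fact~\ref{fact:tail}, each difference is stored for $O(1)$ points of $Z$ on average. However, evaluating $\theta_e(z)$ requires knowing which stored values belong to the same point $z$. Naming the points would cost $\log n$ bits per value.

Instead, a value of magnitude $s$ is stored with about $h+\log s$ bits of the tag of its point. The difficulty is that a small value may be wrongly attributed to a point that is large on $e$. Such a point has magnitude $s$ with probability about $s^{-2}$, and the mistake causes squared error about $s^2$. Every dyadic value of $s$ therefore contributes equally, and a direct estimate diverges. Section~\ref{sec:tags} avoids this by comparing two samples with the same description. A mistake must then be consistent with one actual tag at all magnitudes at once, and this makes the series converge.

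\subsection{Reading Off the Range of a Hyperedge}

Section~\ref{sec:structure} selects $O(n)$ differences from which every $z_u-z_v$ can be recovered as a sum with geometrically decreasing errors. For large hyperedges this is not enough. A different vertex may appear to be the maximum at each scale, and the vertices are too numerous for a union bound over tag collisions.

We therefore cover most of each large hyperedge by \emph{blocks}. A block with $B^k$ vertices can afford a longer tag, and it can afford to store its own range at the finer resolution $2^{-k}$. Each hyperedge has fewer than $B^{k+1}$ vertices whose best block has size $B^k$. Averaging over the apparent maxima among these vertices loses a harmonic sum, which is $O(k+1)$, and the factor $2^{-k}$ absorbs this loss. Section~\ref{sec:main} puts these pieces together.

\section{Warm-Up: Reduction to a Rademacher Bound}\label{sec:reduction}

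We first derive Theorem~\ref{thm:main} from the following estimate, which is proved in Section~\ref{sec:main}.

\begin{theorem}\label{thm:rad}
There is an absolute constant $C_0$ such that $\Rad(T(H))\le C_0\sqrt{nm}$ for every weighted hypergraph $H$ with $n$ vertices and $m$ hyperedges.
\end{theorem}

\begin{lemma}\label{lem:coloring}
Let $\delta=2000\,C_0\sqrt{n/m}$. There is $s\in[-1,1]^E$ with at least $m/200$ coordinates equal to $-1$ such that
\[
\Big|\sum_e s_e\,w(e)Q_e(x)\Big|\le\delta\,Q_H(x)\qquad\text{for all }x\in\R^V .
\]
\end{lemma}

\begin{proof}
Let $P$ be the convex hull of the vectors $(w(e)Q_e(x))_e$ with $Q_H(x)\le1$. It is compact, since we may require $x$ to vanish at one vertex of each component. It contains $0$, and its points are energy vectors with coordinate sum at most $1$.

For each $\xi\in\{\pm1\}^E$, take a saddle point $(s,y)$ of $\langle\xi-y,s\rangle$, maximizing over $s\in[-1,1]^E$ and minimizing over $y\in\frac m\delta(P-P)$. The value is nonnegative, because $s=0$ is allowed. Hence $\langle y',s\rangle\le\langle\xi,s\rangle\le m$ for all $y'\in\frac m\delta(P-P)$, so $|\langle p,s\rangle|\le\delta$ for all $p\in P$. By homogeneity, $s$ and $-s$ satisfy the required inequality. We are done if for some $\xi$ at least $m/100$ coordinates of $s$ are $\pm1$.

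Suppose that this never happens. Since $s_e=\pm1$ whenever $y_e\ne\xi_e$, each $\xi$ agrees with some $y=\frac m\delta(p-p')$, where $p,p'\in P$, outside at most $m/100$ coordinates. At most $m/100$ coordinates satisfy $p_e+p'_e>200/m$. Removing both kinds of coordinates leaves a set $S\subseteq E$ with $|E\setminus S|\le m/50$ and
\begin{equation}\label{eq:pattern}
\xi|_S\in\frac{200}{\delta}\big(T(H_S)-T(H_S)\big),
\end{equation}
where $H_S$ consists of the hyperedges in $S$.

There are at most $2^{0.15m}$ choices of $S$, and each pattern on $S$ has at most $2^{0.02m}$ extensions to $E$. So for one set $S$, at least $2^{0.83m}$ patterns satisfy \eqref{eq:pattern}. Since $\sum_{i\le m/5}\binom mi\le2^{0.73m}$, Fact~\ref{fact:sauer} and Theorem~\ref{thm:rad} give
\[
\frac m5<\frac{400}{\delta}\,C_0\sqrt{nm}=\frac m5 ,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
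While more than $Cn/\epsilon^2$ hyperedges remain, apply Lemma~\ref{lem:coloring}, multiply each $w(e)$ by $1+s_e$, and delete the hyperedges of weight zero. Each round multiplies the number of hyperedges by at most $199/200$. The errors $\delta$ therefore grow at least geometrically, and the last one is at most $2000C_0\epsilon/\sqrt C$. For large $C$ their sum is at most $\epsilon/2$. The final energy then lies between $(1-\epsilon/2)Q_H$ and $\exp(\epsilon/2)Q_H\le(1+\epsilon)Q_H$.
\end{proof}

\section{Chaining with Short Tags}\label{sec:tags}

In this section we bound the Rademacher average of any family of functions that can be computed, level by level, from a small collection of records.

For a vector $y\ne0$ put $|y|_*=\max\{1,\|y\|_\infty\}$, and put $|0|_*=0$. A vector-valued map $\phi$ on $\R^V$ is \emph{$M$-sparse} if $|\phi|_*^2$ is bounded by a gauge of mass at most $M$. By Fact~\ref{fact:tail}, such a map satisfies $\Lambda(|\phi|_*\ge u)\le2M/u^2$, and in particular $\Lambda(\phi\ne0)\le2M$.

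\begin{definition}\label{def:scheme}
A \emph{scheme} with parameter $K\ge2$ and cost $\mathcal C$ consists of the following objects. None of them depends on $\mu$, and the conditions must hold for every admissible $\mu$.
\begin{enumerate}
\item[(S1)] \emph{Records.} There are finitely many maps $\Phi_a:\R^V\to\R^{d_a}$. Each has a level $k_a\ge0$, with $d_a\le K^{k_a+1}$, and a discrete probability distribution $P_a$ on $\R^{d_a}$. They satisfy
\[
\sum_a\bigg(k_a+1+\int_{\Phi_a\ne0}\Big(k_a+1+\log|\Phi_a|_*+\log\frac1{P_a(\Phi_a)}\Big)d\Lambda\bigg)\le\mathcal C .
\]
\item[(S2)] \emph{Probes.} A probe is one coordinate of a record. For each $e\in E$ and $k\ge0$ there is a set $S_{e,k}$ of at most $K^{k+1}$ probes. Each of them is $K^{k+1}$-sparse and belongs to a record of level at least $k$.
\item[(S3)] \emph{States.} For each $e$ and $k\ge0$ there is a $K^{k+1}$-sparse map $\psi_{e,k}$, identically zero for large $k$. The value $\psi_{e,k}(z)$ is a function of the \emph{input}
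\[
I_{e,k}(z)=\big(\psi_{e,k+1}(z),\ (\phi(z))_{\phi\in S_{e,k}}\big),
\]
and $\|\psi_{e,k}(z)\|_\infty\le K\|I_{e,k}(z)\|_\infty$.
\item[(S4)] \emph{Outputs.} For each $e$ there is a real number $\theta_e(z)$ that is a function of $\psi_{e,0}(z)$. It satisfies $|\theta_e(z)|\le K\|\psi_{e,0}(z)\|_\infty$ and $\int\theta_e^2\,d\Lambda\le K$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:scheme}
For every scheme, the set of vectors $(\int\theta_e\,d\Lambda_\mu)_{e\in E}$, with $\mu$ admissible, has Rademacher average $O_K(\sqrt{m\,\mathcal C})$.
\end{theorem}

For the rest of the section, constants may depend on $K$. Choose an arbitrary admissible $\mu_\xi$ for each sign vector $\xi$. Draw $\xi$ uniformly, draw a sample $Z$ from $\mu_\xi$, and put
\[
X_e=\sum_{z\in Z}\theta_e(z).
\]
Since $\int|\theta_e|\,d\Lambda=O(1)$ by sparsity, we have $\E[X_e\mid\xi]=\int\theta_e\,d\Lambda_{\mu_\xi}$ and $\E X_e^2=O(1)$. It suffices to show that $\E\langle\xi,X\rangle=O(\sqrt{m\mathcal C})$. Estimates about a single sample will be proved conditionally on $\xi$.

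\subsection{Tags and Failures}

Fix an integer $h\ge1$. For $j\ge0$, the \emph{$j$-prefix} of a point consists of the first
\[
L_j=C_1(h+j)
\]
bits of its tag. Here $C_1$ is an integer that is large in terms of $K$. The constants in expressions of the form $2^{O(j+1)}$ will not depend on $C_1$.

Define
\[
\alpha_{e,k}(z)=\max\Big\{K^{k+1}|\psi_{e,k+1}(z)|_*,\ \max_{k'\le k,\ \phi\in S_{e,k'}}K^{k'+1}|\phi(z)|_*\Big\}.
\]
By (S2) and (S3), $\alpha_{e,k}^2$ is bounded by a gauge of mass $2^{O(k+1)}$. Iterating $|\psi_{e,k}|_*\le K|I_{e,k}|_*$ gives
\begin{equation}\label{eq:alpha}
|\psi_{e,0}(z)|_*\le\alpha_{e,k}(z)\qquad\text{for all }k\ge0 .
\end{equation}

Consider a pair $(\phi,k)$ for which $E_{\phi,k}=\{e:\phi\in S_{e,k}\}$ is nonempty. For $j\ge k$, give each point the weights
\[
\beta_j(z)=4^j\cdot\frac{|\{e\in E_{\phi,k}:\alpha_{e,k}(z)\ge2^j\}|}{|E_{\phi,k}|},\qquad
\beta(z)=\sum_{j\ge k}\beta_j(z).
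\]
A point is \emph{$j$-heavy} for this pair if $\phi(z)\ne0$ or $\beta(z)\ge2^{-L_j/4}$. Otherwise it is \emph{$j$-light}.

\begin{definition}
The pair $(\phi,k)$ \emph{fails at order $j\ge k$} if two $j$-heavy points have the same $j$-prefix, or if the $j$-light points with some common $j$-prefix have total $\beta_j$-weight greater than $2^{-L_j/16}$.

A point $z$ is \emph{$(e,j)$-relevant} if $I_{e,k}(z)\ne0$ for some $k\le j$. The hyperedge $e$ \emph{fails at order $j\ge0$} if two $(e,j)$-relevant points have the same $j$-prefix, or if some pair $(\phi,k)$ with $k\le j$ and $\phi\in S_{e,k}$ fails at order $j$.
\end{definition}

\begin{lemma}\label{lem:fail}
A pair fails at order $j$ with probability at most $2^{-L_j/10}$. A hyperedge fails at order $j$ with probability at most $2^{-L_j/12}$.
\end{lemma}

\begin{proof}
The weight $\beta$ is at most $4/3$ times the average of $\alpha_{e,k}^2$ over $E_{\phi,k}$. By Fact~\ref{fact:tail}, the $j$-heavy points have intensity at most $2^{O(k+1)}2^{L_j/4}$. So two of them share a $j$-prefix with probability at most $2^{O(k+1)}2^{-L_j/2}$.

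Fact~\ref{fact:tail} also gives $\int\beta_j\,d\Lambda\le2^{O(k+1)}$. For each $j$-prefix, take the square of its total light weight. The sum of these squares has expectation
\[
\int_{\text{light}}\beta_j^2\,d\Lambda+2^{-L_j}\Big(\int_{\text{light}}\beta_j\,d\Lambda\Big)^2\le2^{O(k+1)}2^{-L_j/4}.
\]
By Markov's inequality, the second kind of failure has probability at most $2^{O(k+1)}2^{-L_j/8}$. This proves the first statement when $C_1$ is large.

The $(e,j)$-relevant points have intensity $2^{O(j+1)}$, and $2^{O(j+1)}$ pairs enter the definition of failure for $e$. A union bound gives the second statement.
\end{proof}

The next lemma bounds the weight that a single string can collect from other points, over all orders together.

\begin{lemma}\label{lem:path}
Suppose that $j_0\ge k$ and that $(\phi,k)$ fails at no order $j\ge j_0$. Let $y^*$ be a point with $\phi(y^*)\ne0$, and let $\sigma$ be any infinite string with the same $j_0$-prefix as $y^*$. Then
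\[
\sum_{j\ge j_0}\ \sum_{\substack{z\ne y^*\\ z\text{ has the $j$-prefix of }\sigma}}\beta_j(z)=O(2^{-L_k/16}).
\]
\end{lemma}

\begin{proof}
The terms in which $z$ is $j$-light contribute at most $\sum_{j\ge j_0}2^{-L_j/16}$.

For a point $z\ne y^*$ that occurs in some other term, let $j\ge j_0$ be the first order at which $z$ is heavy and has the prefix of $\sigma$. At most one point corresponds to each $j$. We have $j>j_0$, because $y^*$ is $j_0$-heavy. The point $z$ also has the $(j-1)$-prefix of $\sigma$, so it is $(j-1)$-light. Its entire contribution is thus at most $\beta(z)<2^{-L_{j-1}/4}$. Summing over $j$ completes the proof.
\end{proof}

\subsection{The Description of a Sample}

For a record $a$, let $j_a$ be the least integer $j\ge k_a$ such that no pair $(\phi,k)$, with $\phi$ a coordinate of $\Phi_a$, fails at an order at least $j$. The \emph{description} $D_h$ of $Z$ consists of one unordered list for each record $a$. For every point $z$ with $\Phi_a(z)\ne0$, the list contains the value $\Phi_a(z)$ together with the $j$-prefix of $z$, where
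\begin{equation}\label{eq:length}
j=\max\big\{j_a,\ \big\lceil\log\big(K^{k_a+1}|\Phi_a(z)|_*\big)\big\rceil\big\}.
\end{equation}

\begin{lemma}\label{lem:length}
The entropy of $D_h$ is $O(h\,\mathcal C)$.
\end{lemma}

\begin{proof}
At most $d_a(k_a+1)$ pairs enter the definition of $j_a$. By Lemma~\ref{lem:fail}, $\Prob(j_a>j)\le2^{-j}$ for $j\ge k_a$, so $\E j_a^2=O((k_a+1)^2)$. The length $\nu_a$ of the list is Poisson with mean $\Lambda(\Phi_a\ne0)$. By Cauchy--Schwarz,
\[
\E[\nu_aj_a]=O\big((k_a+1)(1+\Lambda(\Phi_a\ne0))\big).
\]
In a prefix-free code, an entry takes $O\big(h+j_a+\log|\Phi_a(z)|_*+\log(1/P_a(\Phi_a(z)))\big)$ bits, and the end of a list takes $O(1)$ bits. By (S1), the expected total length is $O(h\mathcal C)$.
\end{proof}

\subsection{Two Samples with the Same Description}

Let $(\xi,Z)$ and $(\xi',Z')$ be conditionally independent copies given $D_h$. Each has the original distribution, so the estimates above hold for both. Let $X'$ be the vector computed from $Z'$.

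\begin{lemma}\label{lem:replica}
$\E\|X-X'\|_2^2=O(2^{-h}m)$.
\end{lemma}

\begin{proof}
For each record, fix a bijection between its entries in the two samples that preserves the stored value and the stored prefix. If $\phi\in S_{e,k}$ is a coordinate of $\Phi_a$ and $\phi(y)\ne0$, this bijection gives $y$ a \emph{counterpart} $y^*$ in the other sample, with $\phi(y^*)=\phi(y)$. By \eqref{eq:length}, $y$ and $y^*$ have the same $j$-prefix whenever
\begin{equation}\label{eq:counterpart}
j\le\max\{j_a(Z),j_a(Z')\}\qquad\text{or}\qquad2^j\le K^{k+1}|\phi(y)|_* .
\end{equation}
In particular they have the same $k$-prefix.

Let $J_e$ be the least integer $j\ge0$ such that $e$ fails at no order at least $j$ in either sample. By Lemma~\ref{lem:fail},
\begin{equation}\label{eq:J}
\Prob(J_e>j)\le4\cdot2^{-L_j/12}\qquad(j\ge0).
\end{equation}

\begin{claim}\label{cl:agree}
For $k\ge J_e$, the multiset of pairs $(k\text{-prefix of }z,\ I_{e,k}(z))$ with $I_{e,k}(z)\ne0$ is the same in both samples.
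\end{claim}

\begin{proof}
We use downward induction on $k$. For large $k$ both multisets are empty. By the induction hypothesis, the nonzero values of $\psi_{e,k+1}$, labeled by $k$-prefixes, are the same in both samples. By \eqref{eq:counterpart}, so are the labeled nonzero values of each probe in $S_{e,k}$. Within each sample, the points with nonzero input have distinct $k$-prefixes. Grouping the values by prefix therefore recovers the inputs.
\end{proof}

The \emph{order} at $e$ of a point with $\psi_{e,0}(z)\ne0$ is $j=\lfloor\log|\psi_{e,0}(z)|_*\rfloor$. Such a point is $(e,j)$-relevant, and $|\theta_e(z)|\le K2^{j+1}$. Call it \emph{large} if $j\ge J_e$, and \emph{small} otherwise.

\begin{claim}\label{cl:twin}
A large point $z$ of order $j$ has a unique \emph{twin}: an $(e,j)$-relevant point $z'$ of the other sample with the same $j$-prefix. Moreover $\psi_{e,j}(z')=\psi_{e,j}(z)$, and $\phi(z')=\phi(z)$ whenever $k<j$, $\phi\in S_{e,k}$ and $K^{k+1}|\phi(z)|_*\ge2^j$.
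\end{claim}

\begin{proof}
Uniqueness holds because $e$ does not fail at order $j$. If $j=0$ then $\psi_{e,j}(z)\ne0$. If $j\ge1$ then, by \eqref{eq:alpha} at level $j-1$, either $\psi_{e,j}(z)\ne0$ or some probe satisfies the conditions in the statement. In the first case Claim~\ref{cl:agree} provides a twin. In the second, the counterpart of $z$ is a twin by \eqref{eq:counterpart}.

By uniqueness, the counterpart of $z$ for every such probe is $z'$. Finally, if $\psi_{e,j}$ is nonzero on one of $z,z'$, then Claim~\ref{cl:agree} and uniqueness show that it has the same value on the other.
\end{proof}

Call a large point $z$ \emph{matched} if $\psi_{e,0}(z')=\psi_{e,0}(z)$, and \emph{unmatched} otherwise. If $z$ is matched, then $z'$ is large, has the same order, and has twin $z$. Hence matched points cancel in $X_e-X'_e$. If $J_e=0$, there are no small points, and by Claim~\ref{cl:agree} there are no unmatched ones.

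\paragraph{Unmatched points.}
Let $z$ be unmatched at $e$, with order $j$ and twin $z'$. The states of $z$ and $z'$ agree at level $j$ and differ at level $0$. So there is a largest $k<j$ for which some $\phi\in S_{e,k}$ has $\phi(z)\ne\phi(z')$, and the states agree at level $k+1$. By \eqref{eq:alpha} we have $\alpha_{e,k}(z)\ge2^j$. A term attaining this maximum has the same value on $z'$, either because it is the state or by Claim~\ref{cl:twin}. Thus $\alpha_{e,k}(z')\ge2^j$ as well.

Write $\{z,z'\}=\{y,y'\}$ with $\phi(y)\ne0$, and charge $4^j$ to the triple $(\phi,k,y)$.

Now fix such a triple, and let $y^*$ be the counterpart of $y$. In the sample containing $y^*$, let $j_0\ge k$ be least such that $(\phi,k)$ fails at no order at least $j_0$. By \eqref{eq:counterpart}, $y$ and $y^*$ have the same $j_0$-prefix. Every charge to the triple comes from some $(e,j,y')$ with the following properties:
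\begin{itemize}
\item $e\in E_{\phi,k}$ and $\alpha_{e,k}(y')\ge2^j$;
\item $j\ge j_0$, because $j\ge J_e$ and $j>k$;
\item $y'$ lies in the sample of $y^*$ and has the same $j$-prefix as $y$;
\item $y'\ne y^*$, because $\phi(y')\ne\phi(y)=\phi(y^*)$.
\end{itemize}
Each $(e,j,y')$ produces at most two charges, one with $z=y$ and one with $z=y'$. Apply Lemma~\ref{lem:path} with $\sigma$ equal to the tag of $y$. It shows that the total charge to the triple is $O(|E_{\phi,k}|\,2^{-L_k/16})$.

For each pair $(\phi,k)$, the expected number of points $y$ with $\phi(y)\ne0$ is $O(K^{k+1})$. Also $\sum_\phi|E_{\phi,k}|\le mK^{k+1}$. Therefore
\begin{equation}\label{eq:diagonal}
\E\sum_e\ \sum_{z\text{ unmatched at }e}\theta_e(z)^2=O\Big(m\sum_{k\ge0}K^{2k+2}\,2^{-L_k/16}\Big)=O(2^{-h}m).
\end{equation}

\paragraph{Cross terms.}
Let $Y_e=\sum_{z_1\ne z_2\in Z}|\theta_e(z_1)\theta_e(z_2)|$. Given $\xi$, the numbers of points of the various orders $j$ are independent Poisson variables with means $O(4^{-j})$. The number of pairs of distinct points with orders $j$ and $j'$ is thus an integer with second moment $O(4^{-j-j'})$, and its $L_{3/2}$ norm is $O(4^{-2(j+j')/3})$. By Minkowski's inequality,
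\[
\|Y_e\|_{3/2}=O\Big(\sum_{j,j'\ge0}2^{j+j'}4^{-2(j+j')/3}\Big)=O(1).
\]
H\"older's inequality and \eqref{eq:J} now give $\E\big[Y_e\one[J_e>0]\big]=O(2^{-h})$. The same holds for $Z'$. Together with \eqref{eq:diagonal}, this bounds the contribution of the unmatched points to $\E\|X-X'\|_2^2$ by $O(2^{-h}m)$.

\paragraph{Small points.}
Let $\nu_e$ count the points of the two samples with $\psi_{e,0}\ne0$, so that $\E\nu_e^4=O(1)$. The small points contribute at most $K2^{J_e}\nu_e\one[J_e>0]$ to $|X_e-X_e'|$. By Cauchy--Schwarz and \eqref{eq:J}, this quantity has second moment $O(2^{-h})$. Summing over $e$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scheme}]
Put $F_0=0$ and $F_h=\E[X\mid D_h]$ for $h\ge1$. By Lemma~\ref{lem:replica},
\[
\E\|X-F_h\|_2^2=\tfrac12\E\|X-X'\|_2^2=O(2^{-h}m)\qquad(h\ge1),
\]
and the bound $O(m)$ holds for $h=0$. The difference $F_h-F_{h-1}$ is a function of at most two descriptions, whose joint entropy is $O(h\mathcal C)$ by Lemma~\ref{lem:length}. Lemma~\ref{lem:entropy} yields
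\[
\E\langle\xi,X\rangle=\sum_{h\ge1}\E\langle\xi,F_h-F_{h-1}\rangle
=O\Big(\sum_{h\ge1}\sqrt{h\,\mathcal C\cdot2^{-h}m}\Big)=O(\sqrt{m\mathcal C}).\qedhere
\]
\end{proof}

\section{Blocks and Links}\label{sec:structure}

We now choose the differences that will be stored. The constructions in this section are deterministic. Throughout, $B=2^{12}$.

\subsection{Blocks}

For each $k\ge1$ separately, scan the hyperedges in order of nondecreasing length. As long as the current hyperedge $e$ has at least $B^k$ vertices that lie in no block of level $k$, form a \emph{block} $A$ of \emph{level} $k$ from $B^k$ of them. Give it length $\ell_A=\ell_e$ and an arbitrary \emph{root} $r_A\in A$. The blocks of level $0$ are the singletons, and they have length $0$.

Blocks of one level are disjoint. So there are at most $2nB^{-k}$ blocks of level at least $k$. Let $R_k$ be the set of their roots.

For $v\in e$, let $A(v,e)$ be the block of highest level among those that contain $v$ and have length at most $\ell_e$. Let $e_k$ be the set of $v\in e$ for which $A(v,e)$ has level $k$. After $e$ has been scanned at level $k+1$, fewer than $B^{k+1}$ of its vertices remain uncovered. Hence
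\begin{equation}\label{eq:classes}
|e_k|<B^{k+1}.
\end{equation}

A \emph{membership} is a pair $(v,A)$ such that $A$ has positive level and $A=A(v,e)$ for some $e$. A vertex may have many memberships, and we cannot afford to store $z_v-z_{r_A}$ for all of them. The next lemma lets most of them store a much smaller difference instead.

\begin{lemma}\label{lem:leaders}
Each membership $(v,A)$ can be assigned a membership $(v',A')$, its \emph{leader}, so that the following hold.
\begin{enumerate}
\item[(i)] Every leader is its own leader. Moreover $\ell_{A'}=\ell_A$, and the level of $A'$ is at least that of $A$.
\item[(ii)] Let $\pi(v,A)=r_A$ if $(v,A)$ is a leader, and $\pi(v,A)=v'$ otherwise. The numbers $\gamma_{v,A}=d(v,\pi(v,A))/\ell_A$ satisfy $\gamma_{v,A}\le4$ and $\sum_{(v,A)}\sqrt{\gamma_{v,A}}=O(n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Order each nonempty set $R_p$ by farthest-first traversal~\cite{Gon85}. That is, start anywhere and repeatedly append a point farthest from those already listed. The \emph{radius} of a point is its distance to the earlier points, and the first point has radius $\infty$. For every $\rho>0$, each point of $R_p$ is within distance $\rho$ of a point of radius at least $\rho$.

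List the memberships of a vertex $v$ as $(v,A_1),(v,A_2),\dots$ by increasing level, and call $q$ the \emph{index} of $(v,A_q)$. The level of $A_q$ is at least $q$. By the definition of $A(v,e)$ the lengths strictly increase, so they at least double at each step.

For a membership $(v,A)$ of index $q$, put $p=\lceil q/2\rceil$ and $\rho=2^{p-q}\ell_A$. The root of $A_p$ lies in $R_p$ and is within distance $\rho$ of $v$. So we can choose an \emph{anchor} $u\in R_p$, of radius at least $\rho$, with $d(v,u)\le2\rho$. Group the memberships by the triple $(q,\ell_A,u)$. In each group, choose as leader a membership whose block has the highest level. This gives (i).

A non-leader of index $q$ has $\gamma_{v,A}\le4\cdot2^{-\lfloor q/2\rfloor}$. The square roots of these bounds sum to $O(1)$ for each vertex. A leader has $\gamma_{v,A}\le1$, so it remains to show that there are $O(n)$ leaders.

Fix $q$ and a block $A$. The leaders of index $q$ in $A$ have distinct anchors, at pairwise distance at most $\ell_A+4\rho\le5\ell_A$. So all these anchors, except the earliest one in the traversal, have radius in $[2^{p-q}\ell_A,\,5\ell_A]$. A given point of $R_p$ satisfies this condition for only $O(q)$ powers of two $\ell_A$, and the triple $(q,\ell_A,u)$ determines the leader. There is at most one exception for each block of level at least $q$. The number of leaders of index $q$ is therefore
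\[
O(q)\,|R_{\lceil q/2\rceil}|+2nB^{-q}=O(q\,nB^{-q/2}),
\]
and this sums to $O(n)$.
\end{proof}

\subsection{Links}\label{sec:links}

\begin{lemma}\label{lem:links}
There are sets $U_k\supseteq R_k$ with $|U_k|\le4nB^{-k}$, and for each $k\ge0$ a set of $O(nB^{-k})$ pairs of distinct vertices, called the \emph{links of level $k$}, with the following property. For all distinct $u,v\in U_k$ there are vertices $u',v'$ such that
\begin{enumerate}
\item[(i)] each of the pairs $(u,u')$ and $(v',v)$ either consists of equal vertices or is a link of level $k$ whose endpoints are at distance at most $2d(u,v)$;
\item[(ii)] either $u'=v'$, or $u',v'\in U_{k+1}$ and $d(u',v')\le5d(u,v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $U_0=V$. If $|U_k|<2B$, link all pairs in $U_k$ and put $U_{k+1}=R_{k+1}$.

Otherwise, let $\mathcal N(u)$ consist of the $2B$ points of $U_k$ nearest to $u$, including $u$ itself, and let $\rho(u)$ be the largest of their distances to $u$. Scan $U_k$ in order of nondecreasing $\rho$. Keep $u$ if $\mathcal N(u)$ is disjoint from the corresponding sets of the points kept so far. At most $|U_k|/(2B)$ points are kept, and each $u$ has a kept point $p(u)$ within distance $2\rho(u)$. Link $u$ to all other points of $\mathcal N(u)\cup\{p(u)\}$. Let $U_{k+1}$ consist of $R_{k+1}$ and the kept points.

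In both cases $|U_{k+1}|\le|U_k|/(2B)+2nB^{-k-1}$, and the size bounds follow by induction.

If $u$ and $v$ are linked at level $k$, take $u'=v'=v$. If they are not, then $\rho(u),\rho(v)\le d(u,v)$, and we take $u'=p(u)$ and $v'=p(v)$.
\end{proof}

\section{Hypergraph Sparsification}\label{sec:main}

In this section we construct a scheme of cost $O(n)$ and prove Theorem~\ref{thm:rad}. Rounding errors will be measured by
\[
\omega(y)=\min\{|y|,1/|y|\},\qquad\omega(0)=0 .
\]
This function satisfies $\omega\le1$ and $\sum_{i\in\Z}\omega(2^iy)\le4$ for every $y$.

\subsection{The Records}

\paragraph{Link records.}
Put $\rd(y)=0$ if $|y|<1$. If $2^b\le|y|<2^{b+1}$ with $b\ge0$, let $\rd(y)$ be $y$ rounded toward zero to a multiple of $2^{-b-1}$. Then $|\rd(y)-y|\le\omega(y)$ and $|\rd(y)|_*\le|y|$.

Let $\Gamma_k=16\cdot40^k$. A link $(u,v)$ of level $k$ has the one-dimensional record
\[
\rd\big(\Gamma_k(z_u-z_v)/d(u,v)\big),
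\]
also of level $k$. This record is $\Gamma_k^2$-sparse. Multiplying it by $d(u,v)/\Gamma_k$ gives the \emph{link estimate} of $z_u-z_v$.

\paragraph{Block records.}
For a block $A$ of level $k\ge1$, put
\[
t_A(z)=\max_{v\in A}|z_v-z_{r_A}|/\ell_A .
\]
Since $A$ lies in a hyperedge of length $\ell_A$, the gauge $t_A^2$ has mass at most $1$. Let $\bar t_A$ be the largest power of two not exceeding $t_A$, with $\bar t_A=0$ if $t_A=0$. The record of $A$ has level $k$ and two kinds of coordinates.
\begin{itemize}
\item For each $0\le j\le k$ it has the coordinate $t_{A,j}=\bar t_A\cdot\one[t_A\ge2^{-j}]$. This coordinate is $4^j$-sparse.
\item For each membership $(v,A)$ it has a coordinate $\wh y_{v,A}$, which approximates
\[
y_{v,A}=(z_v-z_{\pi(v,A)})/\ell_A .
\]
If $t_A<1$, then $\wh y_{v,A}=0$. Otherwise $\wh y_{v,A}=g_v/\bar t_A$, where $g_v$ is $\bar t_Ay_{v,A}$ rounded toward zero to an integer. Since $|\wh y_{v,A}|_*^2\le t_A^2+y_{v,A}^2$, this coordinate is $17$-sparse.
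\end{itemize}
A singleton block has no record. We regard it as its own leader and set all of these quantities to zero.

\begin{lemma}\label{lem:cost}
These records satisfy (S1) with $\mathcal C=O(n)$ and an absolute constant $K$.
\end{lemma}

\begin{proof}
A record of level $k$ has at most $B^k+k+1$ coordinates.

The function $\rd$ takes $O(4^b)$ values with absolute value in $[2^b,2^{b+1})$, so we may give each of them probability $\Omega(8^{-b})$. By Fact~\ref{fact:tail}, a link of level $k$ then costs $O((k+1)\Gamma_k^2)$. There are $O(nB^{-k})$ such links and $B>40^2$, so all links together cost $O(n)$.

The record of a block $A$ of level $k$ is nonzero only if $t_A\ge2^{-k}$. It is determined by $\bar t_A$ and, when $t_A\ge1$, by the integers $g_v$. Give the value $\bar t_A=2^{b-k}$ probability $2^{-b-1}$, for $b\ge0$. When $\bar t_A\ge1$, choose the $g_v$ independently, giving each integer $g\ne0$ probability $\gamma_{v,A}/(32g^2)$. This leaves probability at least $1-\gamma_{v,A}/8\ge1/2$ for $g=0$. (If $\gamma_{v,A}=0$, then $g_v$ is always zero.) The integrand in (S1) is at most a constant times
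\[
k+1+\log(2^kt_A)+\one[t_A\ge1]\sum_v\Big(\gamma_{v,A}+\one[g_v\ne0]\Big(\log\frac{32}{\gamma_{v,A}}+\log|g_v|\Big)\Big).
\]
We have $|g_v|\le t_A|y_{v,A}|$. By Cauchy--Schwarz, the right-hand side is a gauge of mass at most $\gamma_{v,A}$. Fact~\ref{fact:tail} and the estimate $\gamma\log(32/\gamma)=O(\sqrt\gamma)$ now bound the cost of $A$ by
\[
O\Big((k+1)4^k+\sum_v\sqrt{\gamma_{v,A}}\Big).
\]
There are at most $nB^{-k}$ blocks of level $k$. By Lemma~\ref{lem:leaders}, all blocks together cost $O(n)$.
\end{proof}

\subsection{Estimating a Difference}

We define estimates $G_k(u,v)$ of $z_u-z_v$ by downward recursion on $k$. Put $G_k(u,u)=0$. For distinct $u,v\in U_k$, fix $u',v'$ as in Lemma~\ref{lem:links}. Let $\wt G$ be the sum of $G_{k+1}(u',v')$ and the link estimates of $z_u-z_{u'}$ and $z_{v'}-z_v$, where a pair of equal vertices contributes zero. Set
\[
G_k(u,v)=\wt G\cdot\one\big[|\wt G|\ge\vartheta\big],\qquad\text{where }\vartheta=40^{-k}d(u,v).
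\]
Resetting small sums to zero keeps $G_k$ sparse, even though links of high level are nonzero on many points.

\begin{lemma}\label{lem:pair}
Let $\Delta(z)=|G_k(u,v)-(z_u-z_v)|$. Then $\Delta(z)\le2\vartheta$ for all $z$, and $\sum_{i\in\Z}\Delta(2^ix)\le5\vartheta$ for all $x$. If $G_k(u,v)\ne0$, then $|z_u-z_v|\ge\vartheta/2$ and $|G_k(u,v)|\le2|z_u-z_v|$.
\end{lemma}

\begin{proof}
We use downward induction on $k$. The recursive call has threshold at most $\vartheta/8$. Each link estimate has error at most $(\vartheta/8)\,\omega(y)$, where $y$ is a fixed linear function of $z$. Hence the error of $\wt G$ is at most $\vartheta/4+\vartheta/4=\vartheta/2$, and its sum over the points $2^ix$ is at most $5\vartheta/8+\vartheta$. The first bound proves the last sentence of the lemma.

When $\wt G$ is reset, the error is $|z_u-z_v|<3\vartheta/2$. These errors form part of a geometric series, so their sum over the points $2^ix$ is at most $3\vartheta$.
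\end{proof}

\subsection{Estimating a Maximum}

The next lemma turns estimates of $p$ numbers into an estimate of their maximum. The overestimates have a small sum of squares, and this will let us combine the sets $e_k$.

\begin{lemma}\label{lem:max}
Let $b_1,\dots,b_p$ be real numbers with maximum $M$, and let $0<\eta\le36$. Suppose that the numbers $l_{v,i}$, for $v\in[p]$ and $i\in\Z$, satisfy
\[
l_{v,i}\le2^ib_v+\eta,\qquad\sum_i|l_{v,i}-2^ib_v|=O(1)\quad\text{for each }v .
\]
Let $\wh M_i$ be the average of those $l_{v,i}$ that are at least $\max_ul_{u,i}-2\eta$. Then $\wh M_i\le2^iM+\eta$, and
\[
\sum_i(\wh M_i-2^iM)_+^2=O(\eta\log2p),\qquad\sum_i(\wh M_i-2^iM)^2=O(1+\eta\log2p).
\]
\end{lemma}

\begin{proof}
The bound $\wh M_i\le2^iM+\eta$ is immediate. Assume that $b_1\ge\dots\ge b_p$. Put
\[
W_i=\{v:2^i(M-b_v)\le4\eta\},\qquad\chi_{v,i}=|l_{v,i}-2^iM|,
\]
and let $\bar\chi_i$ be the average of $\chi_{v,i}$ over $v\in W_i$. For each $v$, the sum of $\chi_{v,i}$ over all $i$ with $v\in W_i$ is at most $O(1)+8\eta=O(1)$. Also $v\in W_i$ implies $|W_i|\ge v$. Therefore
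\[
\sum_i\bar\chi_i=O\Big(\sum_{v=1}^p\frac1v\Big)=O(\log2p).
\]

We claim that $|\wh M_i-2^iM|\le5\bar\chi_i$. Suppose first that $\bar\chi_i\le\eta/2$. Then at least half of the indices in $W_i$ have $l_{v,i}\ge2^iM-\eta$, and all of these enter the average $\wh M_i$. Conversely, every index that enters the average has $l_{v,i}\ge2^iM-3\eta$, so it lies in $W_i$. Thus $|\wh M_i-2^iM|\le2\bar\chi_i$. If instead $\bar\chi_i>\eta/2$, the claim follows from
\[
2^iM-\bar\chi_i-2\eta\le\wh M_i\le2^iM+\eta .
\]

Let $\kappa_i=\min\{2\eta,5\bar\chi_i\}$, so that $\sum_i\kappa_i^2\le10\eta\sum_i\bar\chi_i=O(\eta\log2p)$. We have shown that $(\wh M_i-2^iM)_+\le\kappa_i$. Since $\wh M_i\ge l_{1,i}-2\eta$, we also have $|\wh M_i-2^iM|\le\chi_{1,i}+\kappa_i$. Finally, $\sum_i\chi_{1,i}=O(1)$.
\end{proof}

\subsection{Estimating the Range of a Hyperedge}

Fix $e$. Choose $v_0\in e$ so that $A_0=A(v_0,e)$ has the highest level, and let $r_0$ be the root of $A_0$. Put
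\[
b_v(z)=(z_v-z_{v_0})/\ell_e,\qquad M^\pm(z)=\max_{v\in e}\big(\pm b_v(z)\big).
\]
Then $M^\pm\ge0$ and $N_e=M^++M^-$.

Let $v\in e$ and $A=A(v,e)$, and let $(v',A')$ be the leader of $(v,A)$. For $k$ at most the level of $A$, we estimate $z_v-z_{r_0}$ by
\[
\zeta_{v,k}=
\begin{cases}
G_k(r_A,r_0)+\ell_A\,\wh y_{v,A}&\text{if $(v,A)$ is a leader or $t_{A,k}<1$,}\\[2pt]
G_k(r_{A'},r_0)+\ell_A\,(\wh y_{v',A'}+\wh y_{v,A})&\text{otherwise.}
\end{cases}
\]
The roots $r_A$, $r_{A'}$ and $r_0$ lie in $R_k\subseteq U_k$. By Lemma~\ref{lem:leaders}, the first two are within distance $7\ell_e$ of $r_0$.

Note that $t_{A,k}<1$ exactly when $t_A<1$. In that case $|z_v-z_{r_A}|\le2\ell_A\,\omega(\bar t_A)$. When $t_A\ge1$, we have $|\wh y_{v,A}-y_{v,A}|\le\omega(\bar t_A)$. The same statements hold for $(v',A')$. So in all cases the error of $\zeta_{v,k}$ is at most the error of the estimate $G_k$ that it uses, plus
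\begin{equation}\label{eq:fine}
2\ell_e\big(\omega(\bar t_A)+\omega(\bar t_{A'})\big).
\end{equation}

For $v\in e_k$ define
\[
\wh b_v=(\zeta_{v,k}-\zeta_{v_0,k})/\ell_e,\qquad
\delta_v=2\sum_{D\in\{A,A',A_0,A_0'\}}\omega(t_{D,k}).
\]
Here $A_0'$ is the block of the leader of $(v_0,A_0)$, and the four blocks are counted with multiplicity. Observe that
\[
\omega(t_{D,k})\le\omega(\bar t_D)\le\omega(t_{D,k})+2^{-k},\qquad\bar t_D(2^ix)=2^i\,\bar t_D(x).
\]
With $\eta_k=36\cdot2^{-k}$, Lemma~\ref{lem:pair} and \eqref{eq:fine} therefore give
\begin{equation}\label{eq:vertex}
|\wh b_v-b_v|\le\delta_v+8\cdot2^{-k}+28\cdot40^{-k}\le\delta_v+\eta_k,
\qquad
\sum_{i\in\Z}\big(|\wh b_v-b_v|+\delta_v\big)(2^ix)=O(1).
\end{equation}

For each nonempty $e_k$ and each sign, consider the numbers $\pm\wh b_v-\delta_v$ with $v\in e_k$. Let $\wh M_k^\pm$ be the average of those that are within $2\eta_k$ of the largest. Write $[y]=y$ if $y\ge72$ and $[y]=0$ otherwise. Define
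\[
\wh M^\pm=\max_k\,[\wh M_k^\pm],\qquad\wh N_e=\wh M^++\wh M^- .
\]

\begin{lemma}\label{lem:range}
We have $0\le\wh N_e\le2N_e$, and $\wh N_e(z)=0$ whenever $N_e(z)<36$. For every $x$,
\[
\sum_{i\in\Z}\big(\wh N_e(2^ix)-2^iN_e(x)\big)^2=O(1).
\]
\end{lemma}

\begin{proof}
Fix a sign and omit it from the notation. Let $M_k$ be the maximum that defines $M$, restricted to $e_k$. By \eqref{eq:vertex}, Lemma~\ref{lem:max} applies to $e_k$ along the points $2^ix$, with $\eta=\eta_k$. By \eqref{eq:classes}, $\eta_k\log(2|e_k|)=O((k+1)2^{-k})$.

Since $\wh M_k\le M+36$, a nonzero value of $\wh M$ forces $M\ge36$ and $\wh M\le2M$. This proves the first two assertions.

As $M\ge\max\{0,M_k\}$, we have $(\wh M-M)_+^2\le\sum_k(\wh M_k-M_k)_+^2$. Summing over the points $2^ix$ gives $O(\sum_k(k+1)2^{-k})=O(1)$.

For the other direction, choose $k$ with $M_k(x)=M(x)$. The same $k$ works for every $2^ix$, and at these points
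\[
(M-\wh M)_+\le|M_k-\wh M_k|+M\cdot\one[\wh M_k<72].
\]
By Lemma~\ref{lem:max}, the squares of the first term sum to $O(1)$. In particular the first term is bounded, so the second is nonzero only when $M(2^ix)=O(1)$. Its squares thus form part of a geometric series with sum $O(1)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rad}}

We may assume that $H$ is connected and $m\ge1$. If $H$ is not connected, choose one vertex in each component and add one hyperedge consisting of the chosen vertices. Translating a potential separately on each component makes it vanish on the new hyperedge without changing the other energies. So the old set $T(H)$ is a coordinate projection of the new one, and its Rademacher average is no larger.

\paragraph{Computing $\wh N_e$ level by level.}
The definition of $\wh M_k^\pm$ involves at most $2(|e_k|+1)$ estimates $G_k$, counting both cases in the definition of $\zeta$. Each of them unfolds into at most one recursive call at every higher level. The list of calls does not depend on $z$. By \eqref{eq:classes} there are $O(B^k)$ calls $G_k(u,v)$ at level $k$, and each has $d(u,v)\le7\cdot5^k\ell_e$.

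Let the state $\psi_{e,k}$ consist of
\begin{itemize}
\item the two numbers $\max_{k'\ge k}[\wh M^\pm_{k'}]$, where an empty maximum is zero;
\item the numbers $G_k(u,v)/\ell_e$, for all calls at level $k$.
\end{itemize}
Let $S_{e,k}$ consist of the link records used directly by these calls, and of the block coordinates $t_{D,k}$ and $\wh y$ used in $\wh M_k^\pm$.

There are $O(B^k)$ such probes. They belong to records of level at least $k$, and each is $O(\Gamma_k^2)$-sparse. This is (S2).

By construction, $\psi_{e,k}$ is a function of $\psi_{e,k+1}$ and these probes, and it vanishes for large $k$. A link estimate divided by $\ell_e$ is at most $14\cdot5^k/\Gamma_k\le1$ times the record in absolute value. Also $[\wh M_k^\pm]\le\max_{v\in e_k}|\wh b_v|$. Hence $\|\psi_{e,k}\|_\infty=O(\|I_{e,k}\|_\infty)$. The first two coordinates of the state are $4$-sparse by Lemma~\ref{lem:range}. By Lemma~\ref{lem:pair}, a call with $u\ne v$ satisfies
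\[
|G_k(u,v)/\ell_e|_*\le2|z_u-z_v|\cdot\max\{1/\ell_e,\ 40^k/d(u,v)\},
\]
so it is $O(1600^k)$-sparse. This proves (S3) for a large absolute constant $K$. Note that $\wh N_e$ is the sum of the first two coordinates of $\psi_{e,0}$.

\paragraph{The outputs.}
Add a second copy of every record, probe and state, evaluated at $z/2$ in place of $z$. The image of $\Lambda$ under $z\mapsto z/2$ is $\Lambda/4$. So (S1)--(S3) still hold with a larger absolute $K$, and the cost is still $O(n)$ by Lemma~\ref{lem:cost}. Put $c_e=w(e)\ell_e^2\in[1,4)$ and
\[
\theta_e(z)=c_e\big(\wh N_e(z)^2-4\wh N_e(z/2)^2\big)
=c_e\big(\wh N_e(z)-2\wh N_e(z/2)\big)\big(\wh N_e(z)+2\wh N_e(z/2)\big).
\]

Let $\varepsilon_i=|\wh N_e(2^ix)-2^iN_e(x)|$. At $z=2^ix$, the first factor in parentheses has absolute value at most $\varepsilon_i+2\varepsilon_{i-1}$. By Lemma~\ref{lem:range} this is bounded, so $|\theta_e|=O(\|\psi_{e,0}\|_\infty)$. The second factor is at most $4\cdot2^iN_e(x)$. Thus
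\[
\int\theta_e^2\,d\Lambda=O\Big(\int N_e(x)^2\sum_i(\varepsilon_i+2\varepsilon_{i-1})^2\,d\mu(x)\Big)=O(1),
\]
which is (S4).

\paragraph{Conclusion.}
The series $\sum_i4^{-i}\theta_e(2^ix)$ converges absolutely and telescopes. By Lemma~\ref{lem:range}, its terms vanish for very negative $i$, and its sum is
\[
c_e\lim_{i\to\infty}4^{-i}\wh N_e(2^ix)^2=c_eN_e(x)^2=w(e)Q_e(x).
\]
Hence $(\int\theta_e\,d\Lambda_\mu)_e$ is the energy vector of $\mu$. Every point of $T(H)$ arises in this way from an admissible mixture. Theorem~\ref{thm:scheme}, with $\mathcal C=O(n)$, gives $\Rad(T(H))=O(\sqrt{nm})$. This proves Theorem~\ref{thm:rad}, and with it Theorem~\ref{thm:main}.\qed

\section{Optimality}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Let $N=\lfloor(n-1)/k\rfloor$. Take disjoint vertex sets $V_1,\dots,V_k$ of size $N$ and one further vertex $o$. The hyperedges are the $N^k$ sets $\{o,v_1,\dots,v_k\}$ with $v_i\in V_i$, each of weight $1$. Consider an $\epsilon$-cut sparsifier with weights $\wt w$ and $s\le N^k/8$ hyperedges. Put $a_e=\wt w(e)-1$, where $\wt w(e)=0$ if $e$ was deleted.

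For $S_i\subseteq V_i$, compare the cuts defined by $\{o\}$ and by $\{o\}\cup S_1\cup\dots\cup S_k$. This shows that the sum of $a_e$ over $S_1\times\dots\times S_k$ has absolute value at most $2\epsilon N^k$. Hence, for every assignment $\sigma$ of signs to the vertices,
\[
\Big|\sum_ea_e\prod_{v\in e\setminus\{o\}}\sigma_v\Big|\le2^{k+1}\epsilon N^k .
\]

Choose the signs on $V_2,\dots,V_k$ at random, and then choose those on $V_1$ to maximize the sum. The coefficient $Y_v$ of $\sigma_v$, for $v\in V_1$, is a multilinear polynomial of degree $k-1$ in the random signs. Bonami's inequality $\E Y_v^4\le9^{k-1}(\E Y_v^2)^2$~\cite[Chapter~9]{OD14} and H\"older's inequality give $\E|Y_v|\ge3^{1-k}(\E Y_v^2)^{1/2}$. Therefore
\begin{equation}\label{eq:lower}
\sum_{v\in V_1}\Big(\sum_{e\ni v}a_e^2\Big)^{1/2}=O_k(\epsilon N^k).
\end{equation}

At least half of the vertices $v\in V_1$ lie in at most $2s/N\le N^{k-1}/4$ retained hyperedges. The cut defined by $\{v\}$ shows that these hyperedges have total weight at least $N^{k-1}/2$, so their values $a_e$ sum to at least $N^{k-1}/4$. By Cauchy--Schwarz, each such $v$ contributes $\Omega(N^{k-1}\sqrt{N/s})$ to the left-hand side of \eqref{eq:lower}. It follows that $s=\Omega_k(N/\epsilon^2)$.
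\end{proof}

\end{document}
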